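# All separable infinite-dimensional Banach spaces have isomorphic spaces of Lipschitz functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for infinite-dimensional Banach spaces $X$ and $Y$, the spaces $\mathrm{Lip}_0(X)$ and $\mathrm{Lip}_0(Y)$ are isomorphic if and only if $X$ and $Y$ have the same density character. The same space arises from every net in $X$. This solves two problems of Candido, Cúth and Doucha. The main step shows that the transportation cost space over Hilbert space contains every finite-dimensional normed space, almost isometrically and almost contractively complemented. In particular it has trivial cotype, and $\mathrm{Lip}_0(\ell_2)$ fails the approximation property. We also exhibit a five-dimensional Carnot group $\mathbb G$ with $\mathrm{Lip}_0(\mathbb G)\simeq\mathrm{Lip}_0(\ell_2)$.

## 1. Introduction

All Banach spaces are real. For a pointed metric space $M$, let $\mathrm{Lip}_0(M)$ be the Banach space of Lipschitz functions vanishing at the base point. Its canonical predual $\mathcal F(M)$ is the *Lipschitz-free space*, or *transportation cost space*. It is the completion of the finitely supported measures of total mass zero under the norm
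$$\|\mu\|=\sup\Big\{\int f\,d\mu:\ \mathrm{Lip}(f)\le1\Big\}.$$

### Three problems and the previous results

**Classification.** Candido, Cúth and Doucha [CCD] asked whether there are separable infinite-dimensional Banach spaces $X,Y$ with $\mathrm{Lip}_0(X)\not\simeq\mathrm{Lip}_0(Y)$. They proved that all separable infinite-dimensional $\mathcal L_p$-spaces with the same $p$ have isomorphic Lipschitz spaces. Earlier, Dutrieux and Ferenczi [DF] had proved $\mathcal F(C(K))\simeq\mathcal F(c_0)$ for infinite metrizable compacta $K$. Nonseparable results appear in [CK, CG], and [CG] records the problem for spaces of any common density.

**Nets.** Question 3 of [CCD] asks whether $\mathrm{Lip}_0(X)\simeq\mathrm{Lip}_0(\mathcal N)$ for a net $\mathcal N$ in $X$. This is proved there for finite-dimensional $X$. Aliaga and Medina [AM] showed that $\mathrm{Lip}_0(X)$ is isomorphic to a complemented subspace of $\mathrm{Lip}_0(\mathcal N)$. They noted that the isomorphism was not known for any infinite-dimensional $X$.

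**Cotype.** Bourgain [B] proved that $\mathcal F(\ell_1)$ has trivial cotype. García-Lirola and Grelier [GG] recorded a dichotomy: either $\mathcal F(\ell_2)$ has finite cotype, or $\mathcal F(X)$ has trivial cotype for every infinite-dimensional $X$. Recent work establishes finite cotype for the free spaces over diamond graphs [DKOS] and over all snowflaked metric spaces [S].

### New results

We settle all three problems. Fix a sequence $(E_n)$ that is dense, in the Banach–Mazur distance, among nonzero finite-dimensional normed spaces. For an infinite cardinal $\kappa$, put
$$U_\kappa=\Big(\bigoplus_{(n,\alpha)\in\mathbb N\times\kappa}E_n\Big)_{\ell_\infty}.$$
For $\kappa=\aleph_0$ this is Johnson's universal dual space [J]. A subset $M$ of a metric space is *coarsely dense* if, for some $b>0$, every point is within distance $b$ of a point of $M$. Examples are the whole space and any net.

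**Theorem 1.** *Let $X$ be an infinite-dimensional Banach space of density character $\kappa$. For every coarsely dense $M\subseteq X$,*
$$\mathrm{Lip}_0(M)\simeq U_\kappa .$$
*For infinite-dimensional $X$ and $Y$, we have $\mathrm{Lip}_0(X)\simeq\mathrm{Lip}_0(Y)$ if and only if $\operatorname{dens}X=\operatorname{dens}Y$.*

The preduals behave very differently. For infinite-dimensional $Y$, Cúth and Kalenda [CuK] proved that $\mathcal F(Y)\simeq\mathcal F(\ell_2)$ forces $Y\simeq\ell_2$.

Write $E\prec_C Y$ if there are operators $J:E\to Y$ and $Q:Y\to E$ with $QJ=I_E$ and $\|J\|\|Q\|\le C$. Then $E$ is $C$-isomorphic to a $C$-complemented subspace of $Y$.

**Theorem 2.** *For every infinite-dimensional Banach space $X$, every finite-dimensional normed space $E$ and every $\varepsilon>0$, we have $E\prec_{1+\varepsilon}\mathcal F(X)$.*

**Corollary 3.** *Let $X$ be an infinite-dimensional Banach space.*

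1. *$\mathcal F(X)$ has trivial cotype. Every finite metric space embeds in the Wasserstein-1 space over $X$ with distortion arbitrarily close to $1$.*
2. *$\mathrm{Lip}_0(X)$ contains a complemented copy of $Y^*$ whenever $\operatorname{dens}Y\le\operatorname{dens}X$. It fails the approximation property and is not a Grothendieck space.*

Godefroy asked whether $\mathrm{Lip}_0(\ell_2)$ has the approximation property (see [HR]). Failure of the Grothendieck property was known for several classes of spaces $X$ [BKS].

The same phenomenon occurs in a doubling metric space.

**Theorem 4.** *Let $\mathbb G=J^3(\mathbb R)$ be the five-dimensional model filiform Carnot group, and let $M\subseteq\mathbb G$ be coarsely dense. There is a constant $C$ such that $E\prec_C\mathcal F(M)$ for every finite-dimensional $E$. Moreover, $\mathrm{Lip}_0(M)\simeq\mathrm{Lip}_0(\ell_2)$.*

We do not settle Bourgain's question whether $\mathcal F(\mathbb R^2)$ has finite cotype. The dimension in our Euclidean construction depends on $E$ and $\varepsilon$.

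### The method

We use the multiscale idea of Gartland, Ostrovskii, Rabani and Young [GORY]. They place a random measure of total mass zero at each of many scales, normalized so that the transportation costs are comparable. The costs add over the scales, while a single gradient estimate controls all scales at once. They use this gap to bound $L_1$-distortion from below.

We use a gap of this kind to construct embeddings. Represent the points of a finite metric space $Z$ by connected "wires", with a gap of length $d(x,y)$ between the wires of $x$ and $y$. Superpose $N$ independent copies at widely separated scales. Crossing all the gaps costs $N\,d(x,y)$, whereas travelling along all the wires costs only $O(\sqrt N)$. After division by $N$, only the metric of $Z$ remains.

Wires also appear in the work of Andoni, Naor and Neiman [ANN] on Wasserstein-$p$ spaces, where they are cheap because $p>1$. Our use of product measures is related to the lifting argument of Godefroy and Kalton [GK].

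## 2. Preliminaries

We use the following standard facts.

- If $S\subseteq M$, then $\mathcal F(S)\subseteq\mathcal F(M)$ isometrically. Lipschitz maps from $S$ to $\mathbb R$ or to $\ell_\infty$ extend to $M$ with the same constant.
- A Lipschitz map $\Phi$ from $M$ to a Banach space induces an operator $\overline\Phi\mu=\int\Phi\,d\mu$ on $\mathcal F(M)$ of norm $\mathrm{Lip}(\Phi)$. Consequently every operator $J$ on $\mathcal F(M)$ has norm $\sup_{x\ne y}\|J(\delta_x-\delta_y)\|/d(x,y)$.
- A compactly supported finite signed Borel measure of total mass zero defines an element of $\mathcal F(M)$.

We also use three classical theorems.

- **Dvoretzky [D].** Every infinite-dimensional Banach space contains, for all $n$ and $\varepsilon>0$, a subspace $(1+\varepsilon)$-isomorphic to $\ell_2^n$.
- **Godefroy–Kalton [GK, Theorem 3.1].** If $E$ is a separable Banach space, then $E\prec_1\mathcal F(E)$.
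- **Pełczyński's decomposition method** (see [CCD]). If $U\simeq\ell_\infty(U)$ and each of $U,Y$ is isomorphic to a complemented subspace of the other, then $U\simeq Y$.

The following notion gives complemented copies in every ambient space at once.

**Definition.** A compact metric space $S$ *carries* a nonzero finite-dimensional space $E$ *with constant $C$* if there are Lipschitz maps $\iota:S\to\ell_\infty$ and $\Phi:\ell_\infty\to E$, and an operator $J:E\to\mathcal F(S)$, such that
$$\overline{\Phi\circ\iota}\;J=I_E,\qquad \|J\|\,\mathrm{Lip}(\iota)\,\mathrm{Lip}(\Phi)\le C .$$

**Lemma 5.** *Suppose $S$ carries $E$ with constant $C$.*

1. *If $S'$ is bi-Lipschitz equivalent to $S$ with distortion $D$, and $0\neq E'\prec_K E$, then $S'$ carries $E'$ with constant $CDK$.*
2. *For every $C'>C$, some finite subset of $S$ carries $E$ with constant $C'$.*
3. *For every metric space $M\supseteq S$, there are a $1$-Lipschitz map $\Psi:M\to E$ and an operator $J:E\to\mathcal F(S)$ with $\overline\Psi J=I_E$ and $\|J\|\le C$. In particular, $E\prec_C\mathcal F(M)$.*

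*Proof.* For (1), compose the maps.

For (2), put $Q=\overline{\Phi\circ\iota}$. Since $E$ is finite-dimensional, $J$ is a norm limit of operators $J_m:E\to\mathcal F(S_m)$ with $S_m\subseteq S$ finite. Then $QJ_m\to I_E$. For large $m$, use $J_m(QJ_m)^{-1}$.

For (3), extend $\iota$ to $M$ with the same constant, compose with $\Phi$, and rescale. ∎

## 3. Extending many scales at once

In Sections 3, 4 and 6, $(Z,d)$ is a finite metric space with $|Z|\ge2$ and diameter at most $1$. Let $\tau$ be its least positive distance. Fix $z_0\in Z$ and write $\hat z=\delta_z-\delta_{z_0}\in\mathcal F(Z)$. Thus $\|\hat z\|\le1$ and $\|\hat x-\hat y\|=d(x,y)$.

Fix $\varepsilon\in(0,1)$ and put
$$R=1/\varepsilon,\qquad \gamma=\varepsilon^2\tau/16 .$$
A *labelling at scale $r$* of a metric space $\Omega$ is a surjection $\lambda:\Omega\to Z$ such that:

- **(L1)** $d_\Omega(u,v)\ge r\,d(\lambda(u),\lambda(v))$ for all $u,v\in\Omega$;
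- **(L2)** $\lambda$ takes at most two values on each set of diameter at most $8Rr$.

**Lemma 6.** *Let $\Omega$ be a subset of a Banach space $B$. Let $\lambda_1,\dots,\lambda_N$ be labellings of $\Omega$ at scales $r_1,\dots,r_N$, where $r_{k+1}\le\gamma r_k$. Then there is a $(1+2\varepsilon)$-Lipschitz map $\Phi:B\to\mathcal F(Z)$ with*
$$\Phi(u)=\sum_{k=1}^N r_k\,\widehat{\lambda_k(u)}\qquad(u\in\Omega).$$

*Proof.* First consider one labelling $\lambda$ at scale $1$. On $B$, put
$$a_z(u)=\operatorname{dist}(u,\lambda^{-1}(z)),\qquad a(u)=\min_z a_z(u)=\operatorname{dist}(u,\Omega).$$
Write $[s]=\min\{1,\max\{0,s\}\}$. For $x\ne y$, define
$$\psi_{xy}=\hat x+\Big[\frac12+(1+\varepsilon)\frac{a_x-a_y}{2d(x,y)}\Big](\hat y-\hat x).$$
This map is $(1+\varepsilon)$-Lipschitz and has norm at most $1$ everywhere. Also $\psi_{xy}=\psi_{yx}$, and
$$\psi_{xy}(u)=\hat x\quad\text{whenever}\quad a_y(u)-a_x(u)\ge\frac{d(x,y)}{1+\varepsilon}.\tag{1}$$

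Let $O=\{a<2R\}$. For $u\in O$, the set $T(u)=\{z:a_z(u)<3R\}$ is nonempty, and has at most two elements by (L2). Define $\psi(u)=\psi_{xy}(u)$ for any pair $\{x,y\}\supseteq T(u)$. This is unambiguous: if $T(u)=\{x\}$, then $a_y(u)-a_x(u)>R>1$ for every $y\neq x$, so (1) applies.

The larger set $\{z:a_z(u)<4R\}$ also has at most two elements. It contains $T(u')$ for every $u'\in O$ with $\|u'-u\|<R$. Hence $\psi$ agrees with a single $\psi_{xy}$ near each point of $O$.

Put $\phi=[\tfrac32-\varepsilon a]\,\psi$ on $O$, and $\phi=0$ elsewhere. The cutoff is $\varepsilon$-Lipschitz and vanishes for $a\ge3R/2$. So $\phi$ is locally $(1+2\varepsilon)$-Lipschitz on $B$.

Let $\eta=\varepsilon\tau/4$. By (L1), $a_x+a_y\ge d(x,y)$. If $a_x(u)<\eta$, then for all $y\ne x$,
$$a_y(u)-a_x(u)\ge d(x,y)-2\eta\ge(1-\varepsilon/2)\,d(x,y)\ge\frac{d(x,y)}{1+\varepsilon}.$$
Thus $\phi=\hat x$ on the open set $\{a_x<\eta\}$. In particular, $\phi$ extends $u\mapsto\widehat{\lambda(u)}$ and is locally constant outside $\{\eta\le a\le2R\}$.

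By scaling, each map $u\mapsto r_k\widehat{\lambda_k(u)}$ has a locally $(1+2\varepsilon)$-Lipschitz extension $\phi_k$ that is locally constant outside the shell
$$\{u:\ \eta r_k\le\operatorname{dist}(u,\Omega)\le2Rr_k\}.$$
These shells are pairwise disjoint, since $2R\gamma<\eta$. Near any point, therefore, all but at most one of the $\phi_k$ are constant. The sum $\Phi=\sum_k\phi_k$ is locally $(1+2\varepsilon)$-Lipschitz. Since $B$ is convex, the same bound holds globally. ∎

## 4. The Euclidean construction

**Proposition 7.** *A compact subset of a finite-dimensional Euclidean space carries $\mathcal F(Z)$ with constant $(1+\varepsilon)(1+2\varepsilon)$.*

*Proof.* **The wires.** In the Euclidean space $\mathbb R^Z$, let $v_x=16R\,e_x$ for $x\in Z$. From each segment $[v_x,v_y]$, delete the open middle subsegment of length $d(x,y)$. Let $W$ be the union of what remains, and let $\ell$ be its total length.

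Each $u\in W$ has at most two nonzero coordinates, and exactly one coordinate exceeding $8R$. Let $\lambda(u)\in Z$ be the index of that coordinate.

Suppose $\lambda(u)=x\ne y=\lambda(w)$ and $|u-w|\le8R$. Since $u_x>8R$ and $w_y>8R$, we have $w_x>0$ and $u_y>0$. So $u$ and $w$ both lie on $[v_x,v_y]$, on opposite sides of the gap, and $|u-w|\ge d(x,y)$. This proves (L1) at scale $1$, since it is trivial for pairs at distance greater than $8R$. It also shows that $y$ is determined by $u$, which proves (L2).

**The scales.** Choose an integer $N\ge(\ell/(\varepsilon\tau))^2$, put $r_k=\gamma^k$, and let
$$\Omega=r_1W\times\dots\times r_NW\subseteq(\mathbb R^Z)^N,$$
with the Euclidean metric. Coordinate projections are $1$-Lipschitz, so $\lambda_k(\omega)=\lambda(\omega_k/r_k)$ is a labelling at scale $r_k$. Embed $\Omega$ isometrically in $\ell_\infty$, and let $\Phi:\ell_\infty\to\mathcal F(Z)$ be given by Lemma 6.

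**The measures.** Let $\xi_1,\dots,\xi_N$ be independent points of $W$, each distributed according to normalized length. Put $\omega=(r_1\xi_1,\dots,r_N\xi_N)$. For $u\in\mathbb R^Z$, let $\omega^{k,u}$ be obtained from $\omega$ by replacing $\xi_k$ with $u$. Let $P_{k,x}$ be the law of $\omega^{k,v_x}$, a probability measure on $\Omega$. Define $J:\mathcal F(Z)\to\mathcal F(\Omega)$ by
$$J\nu=\frac1N\sum_{k=1}^N\frac1{r_k}\sum_{x\in Z}\nu(\{x\})\,P_{k,x}.\tag{2}$$
The points $\omega^{k,v_x}$ and $\omega^{k,v_y}$ have the same labels at all scales other than the $k$-th. Hence
$$\Phi(\omega^{k,v_x})-\Phi(\omega^{k,v_y})=r_k(\delta_x-\delta_y),$$
and so $\overline\Phi J=I$.

**The norm of $J$.** Fix $x\ne y$. By extension and mollification, it suffices to test $J(\delta_x-\delta_y)$ against smooth functions $f$ on $(\mathbb R^Z)^N$ with $|\nabla f|\le1$. Let $\nabla_kf$ be the gradient in the $k$-th block of coordinates. Integrate along $[v_x,v_y]$ with respect to length, and treat the gap separately:
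$$
\begin{aligned}
\frac1{r_k}\Big|\int f\,d(P_{k,x}-P_{k,y})\Big|
&\le\int_{[v_x,v_y]}\mathbb E|\nabla_kf(\omega^{k,u})|\,du\\
&\le d(x,y)+\int_W\mathbb E|\nabla_kf(\omega^{k,u})|\,du\\
&=d(x,y)+\ell\,\mathbb E|\nabla_kf(\omega)|.
\end{aligned}
$$
The last expression involves the same random point $\omega$ for every $k$. By Cauchy–Schwarz, $\sum_k|\nabla_kf(\omega)|\le\sqrt N$. Averaging over $k$ gives
$$\|J(\delta_x-\delta_y)\|\le d(x,y)+\frac{\ell}{\sqrt N}\le(1+\varepsilon)\,d(x,y).$$
Thus $\|J\|\le1+\varepsilon$. ∎

We now pass from $\mathcal F(Z)$ to an arbitrary nonzero finite-dimensional space $E$. By Godefroy–Kalton, $E\prec_1\mathcal F(E)$. The perturbation argument of Lemma 5(2) then gives, for every $\varepsilon>0$,
$$E\prec_{1+\varepsilon}\mathcal F(Z)\quad\text{for some finite metric space }Z.\tag{3}$$
Rescaling $Z$ does not change the isometry class of $\mathcal F(Z)$, so we may assume that its diameter is at most $1$. Combining (3), Proposition 7, Dvoretzky's theorem and Lemma 5(1)–(2) proves the following.

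**Proposition 8.** *Let $X$ be an infinite-dimensional Banach space. For every nonzero finite-dimensional $E$ and every $\varepsilon>0$, some finite subset of $X$ carries $E$ with constant $1+\varepsilon$.*

Theorem 2 follows from Proposition 8 and Lemma 5(3).

## 5. The classification

**Lemma 9.** *Let $(S_i)_{i\in I}$ be finite subsets of a metric space $M$, where $S_i$ carries $F_i$ with constant $C$. Put $D_i=\operatorname{diam}S_i$. If the open $D_i$-neighbourhoods of the sets $S_i$ are pairwise disjoint, then*
$$\Big(\bigoplus_{i\in I}F_i\Big)_{\ell_1}\prec_{6C}\mathcal F(M).$$

*Proof.* Take $\Psi_i$ and $J_i$ from Lemma 5(3). After subtracting a constant, we may assume that $\Psi_i$ vanishes at a point of $S_i$. Then $\|\Psi_i\|\le2D_i$ on the $D_i$-neighbourhood of $S_i$. The map
$$\Theta_i(u)=\max\{0,\,1-\operatorname{dist}(u,S_i)/D_i\}\,\Psi_i(u)$$
is therefore $3$-Lipschitz. It agrees with $\Psi_i$ on $S_i$ and vanishes outside that neighbourhood.

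At each point at most one $\Theta_i$ is nonzero. So $\Theta=(\Theta_i)_i$ is $6$-Lipschitz into the $\ell_1$-sum. The operator $J((e_i)_i)=\sum_iJ_ie_i$ has norm at most $C$, and $\overline\Theta J=I$. ∎

The next lemma is a standard compactness argument; compare [J] and [CCD, Lemma 1.3].

**Lemma 10.** *If $M$ is a metric space of density character at most $\kappa$, then $\mathrm{Lip}_0(M)\prec_2U_\kappa$.*

*Proof.* Let $M_0$ be a dense subset of cardinality at most $\kappa$ containing the base point. Let $I$ be the family of finite subsets of $M_0$ containing the base point. Restriction defines a contraction
$$\mathrm{Lip}_0(M)\to V:=\Big(\bigoplus_{F\in I}\mathrm{Lip}_0(F)\Big)_{\ell_\infty}.$$
Choose an ultrafilter $\mathcal U$ on $I$ containing every set $\{F:F\supseteq F_0\}$ with $F_0\in I$. For $(f_F)\in V$, the function $u\mapsto\lim_{\mathcal U}f_F(u)$ on $M_0$ has Lipschitz constant at most $\|(f_F)\|$. It extends uniquely to $M$. This defines a linear left inverse of norm at most $1$, so $\mathrm{Lip}_0(M)\prec_1V$.

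Finally, $|I|\le\kappa$, and each nonzero $\mathrm{Lip}_0(F)$ is $2$-isomorphic to some $E_n$. Hence $V\prec_2U_\kappa$. ∎

**Proof of Theorem 1.** Suppose every point of $X$ is within $b>0$ of a point of $M$. By Proposition 8, choose finite sets $T_n\subset X$ carrying $E_n^*$ with constant $2$. Dilate each so that its distinct points are at least $4b$ apart.

Take any translate of $T_n$ and move each of its points by at most $b$ into $M$. Distances change by factors between $1/2$ and $3/2$. The resulting subset of $M$ therefore carries $E_n^*$ with constant $6$.

Let $\Lambda$ be a maximal $\frac12$-separated subset of the unit sphere of $X$. By Riesz's lemma its span is dense, so $|\Lambda|=\kappa$. Put $b_n=b+\max_{u\in T_n}\|u\|$, and choose numbers $t_n$ with
$$t_n>12b_n,\qquad t_{n+1}-3b_{n+1}>t_n+3b_n .$$
The closed balls $B(t_nv,3b_n)$, for $(n,v)\in\mathbb N\times\Lambda$, are pairwise disjoint.

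Move $t_nv+T_n$ into $M$ as above. The resulting set lies in $B(t_nv,b_n)$ and has diameter at most $2b_n$. Lemma 9 applies to these sets and gives
$$\Big(\bigoplus_{(n,v)\in\mathbb N\times\Lambda}E_n^*\Big)_{\ell_1}\prec_{36}\mathcal F(M).$$
Taking adjoints, $U_\kappa\prec_{36}\mathrm{Lip}_0(M)$. Lemma 10 gives $\mathrm{Lip}_0(M)\prec_2U_\kappa$. Since $\ell_\infty(U_\kappa)$ is isometric to $U_\kappa$, Pełczyński's method yields $\mathrm{Lip}_0(M)\simeq U_\kappa$.

It remains to distinguish different densities, which is known (see [CK]). Let $\kappa<\kappa'$ be infinite cardinals. The space $U_\kappa$ has a separating family of $\kappa$ functionals. The space $U_{\kappa'}$ does not, since it contains $c_0(\kappa')$, on which every functional has countable support. Hence $U_\kappa\not\simeq U_{\kappa'}$. ∎

**Proof of Corollary 3.** (1) Theorem 2 with $E=\ell_\infty^n$ shows that $\mathcal F(X)$ has trivial cotype. Given a finite metric space $Z$, let a finite set $S\subset X$ carry $\mathcal F(Z)$ with constant $1+\varepsilon$, through an operator $J$. Let $\sigma$ be the uniform probability measure on $S$. For small $c>0$, all the measures $\sigma+cJ\hat z$ are probability measures. By Kantorovich duality, $z\mapsto\sigma+cJ\hat z$ has distortion at most $1+\varepsilon$ in the Wasserstein-1 metric.

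(2) Lindenstrauss [L] proved that $Y^*\prec_1\mathrm{Lip}_0(Y)$ for every Banach space $Y$. Lemma 10 and Theorem 1 give the first assertion.

Take a separable $Y$ without the approximation property [E]. This property passes to complemented subspaces, and from $Y^*$ to $Y$. So $\mathrm{Lip}_0(X)$ fails it. Taking $Y=c_0$ gives a complemented copy of $\ell_1$, which a Grothendieck space cannot contain. ∎

## 6. A five-dimensional example

In Section 4, the saving of $\sqrt N$ came from orthogonal directions. In a fixed dimension we obtain it from independent mean-zero random variables.

The group $\mathbb G$ (see [W]) is $\mathbb R^5$, with coordinates $(t,w)=(t,w_0,w_1,w_2,w_3)$. Its Carnot–Carathéodory metric $d_{\mathbb G}$ is defined by the orthonormal horizontal frame
$$\partial_t+w_1\partial_{w_0}+w_2\partial_{w_1}+w_3\partial_{w_2},\qquad \partial_{w_3}.$$
The coordinate $t$ is $1$-Lipschitz. For a smooth function $u$, the curve
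$$j_tu=(t,u(t),u'(t),u''(t),u'''(t))$$
is horizontal, with speed $(1+u^{(4)}(t)^2)^{1/2}$.

Put $|w|_*=\max_{0\le i\le3}|w_i|^{1/(4-i)}$, a subadditive function. There is an absolute constant $A$ such that
$$A^{-1}|w-w'|_*\le d_{\mathbb G}\big((t,w),(t,w')\big)\le A|w-w'|_*.\tag{4}$$
Indeed, translating $t$ and adding the jet of a cubic polynomial are isometries, which reduces (4) to $t=0$ and $w'=0$. The dilation $(t,(w_i))\mapsto(st,(s^{4-i}w_i))$ multiplies distances by $s$. So (4) follows from compactness of $\{|w|_*=1\}$.

**Proposition 11.** *For every $Z$, a compact subset of $\mathbb G$ carries $\mathcal F(Z)$ with constant $48A^2$.*

*Proof.* We use Section 3 with $\varepsilon=1/2$, so that $8R=16$ and $\gamma=\tau/64$.

**The wires.** Choose smooth $1$-periodic functions $h_x$, $x\in Z$, with these properties:

- no three of them agree at a point;
- every two agree somewhere;
- if $x\neq y$ and $h_x(s)=h_y(s)$, then $|h_x'(s)-h_y'(s)|=d(x,y)^3$.

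To construct them, start from distinct constant values. In successive time intervals, swap two adjacent values smoothly, with a single crossing at the prescribed relative slope. Use such swaps to reverse the order and then to restore it.

Let $H=\max_x\|h_x^{(4)}\|_\infty$ and $\theta=(HN)^{-1/3}$. Define
$$\Delta_s(x,y)=\max_{0\le i\le3}\big|\theta^{\,i-1}(h_x-h_y)^{(i)}(s)\big|^{1/(4-i)}.$$
For all sufficiently large $N$, all $s$, and all distinct $x,y,y'$:

- **(a)** $\Delta_s(x,y)\ge d(x,y)/2$;
- **(b)** $\Delta_s(x,y)=d(x,y)$ if $h_x(s)=h_y(s)$;
- **(c)** $\max\{\Delta_s(x,y),\Delta_s(x,y')\}>8$.

For (a), use the term $i=1$ near the zeros of $h_x-h_y$. Away from them, the term $i=0$ tends uniformly to infinity as $\theta\to0$. For (b), the terms $i=2,3$ tend to zero. For (c), use the term $i=0$, compactness, and the absence of triple crossings.

Fix such an $N$, large enough that also
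$$\frac{2\sqrt{2|Z|}}{\theta\sqrt N}\le A\tau.\tag{5}$$
This is possible because $\theta\sqrt N=H^{-1/3}N^{1/6}$.

**The scales.** Choose an integer $q\ge64/\tau$ such that $\Delta_s(x,y)/(q-1)\le\tau/4$ for all $s,x,y$. Put
$$L_k=q^{-k},\qquad r_k=\theta L_k,\qquad \rho_k=r_k/(12A).$$
For $\mathbf z\in Z^N$, let
$$u_{\mathbf z}(t)=\sum_{k=1}^N r_k^3L_k\,h_{z_k}(t/L_k),$$
and let $\Omega=\{j_tu_{\mathbf z}:t\in[0,1],\ \mathbf z\in Z^N\}$.

The $i$-th derivative of the $k$-th summand is $r_k^{4-i}\theta^{i-1}h_{z_k}^{(i)}(t/L_k)$. In particular $|u_{\mathbf z}^{(4)}|\le N\theta^3H=1$, so each curve $t\mapsto j_tu_{\mathbf z}$ has speed at most $2$.

Suppose $\mathbf z$ and $\mathbf z'$ first differ at index $k$. By (4), subadditivity, the choice of $q$, and (a),
$$d_{\mathbb G}(j_tu_{\mathbf z},j_tu_{\mathbf z'})\ge\frac{r_k}{A}\Big(\Delta_{t/L_k}(z_k,z_k')-\frac\tau4\Big)\ge\frac{r_k}{2A}\,\Delta_{t/L_k}(z_k,z_k').$$
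For any $t'$, the left side is at most
$$d_{\mathbb G}(j_tu_{\mathbf z},j_{t'}u_{\mathbf z'})+2|t-t'|\le3\,d_{\mathbb G}(j_tu_{\mathbf z},j_{t'}u_{\mathbf z'}).$$
Consequently,
$$d_{\mathbb G}(j_tu_{\mathbf z},j_{t'}u_{\mathbf z'})\ge2\rho_k\,\Delta_{t/L_k}(z_k,z_k')\ge\rho_k\,d(z_k,z_k').\tag{6}$$

The curves are thus disjoint, and we may define $\lambda_k(j_tu_{\mathbf z})=z_k$. For $i<k$ we have $\tau\rho_i>16\rho_k$. So, by (6), points within distance $16\rho_k$ have the same labels at all indices below $k$.

For such points, (6) gives (L1) at scale $\rho_k$, and for more distant points (L1) is trivial. Three points with distinct $k$-th labels and mutual distances at most $16\rho_k$ would contradict (6) and (c). This gives (L2).

Embed $\Omega$ isometrically in $\ell_\infty$. Lemma 6 provides a $2$-Lipschitz map $\Phi:\ell_\infty\to\mathcal F(Z)$ with $\Phi(j_tu_{\mathbf z})=\sum_k\rho_k\hat z_k$.

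**The measures.** Let $t\in[0,1]$ and $\mathbf z\in Z^N$ be independent and uniform. Let $P_{k,x}$ be the law of $j_tu_{\mathbf z}$ conditioned on $z_k=x$. Define $J$ by formula (2). Then $\overline\Phi J=(12A)^{-1}I$. It remains to prove that $\|J\|\le2A$.

Fix $x\ne y$ and a $1$-Lipschitz function $f$ on $\Omega$. Put
$$g_{\mathbf z}(t)=f(j_tu_{\mathbf z}),\qquad \zeta_k=|Z|\big(\mathbf 1_{z_k=x}-\mathbf 1_{z_k=y}\big).$$
Each $g_{\mathbf z}$ is $2$-Lipschitz. The variables $\zeta_k$ are independent, with mean zero and variance $2|Z|$. Writing $\mathbb E$ for expectation in $\mathbf z$, we have
$$\int f\,d(P_{k,x}-P_{k,y})=\mathbb E\Big[\zeta_k\int_0^1g_{\mathbf z}(t)\,dt\Big].$$

Choose $s_0\in[0,1)$ with $h_x(s_0)=h_y(s_0)$. Let $\beta$ be the $1$-periodic function equal to $\mathbf 1_{s>s_0}-s$ on $[0,1)$, so that $|\beta|\le1$. Integration by parts on each interval $[mL_k,(m+1)L_k]$ gives
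$$\int_0^1g_{\mathbf z}(t)\,dt=L_k\sum_{m=0}^{q^k-1}g_{\mathbf z}\big(L_k(m+s_0)\big)+L_k\int_0^1\beta(t/L_k)\,g_{\mathbf z}'(t)\,dt .$$

At a time $t=L_k(m+s_0)$, changing $z_k$ from $x$ to $y$ moves $j_tu_{\mathbf z}$ by at most $Ar_kd(x,y)$, by (4) and (b). Hence $|\mathbb E[\zeta_kg_{\mathbf z}(t)]|\le Ar_kd(x,y)$ at these times. Summing over $k$ and using $L_k/r_k=1/\theta$, we obtain
$$
\begin{aligned}
\Big|\int f\,dJ(\delta_x-\delta_y)\Big|
&\le A\,d(x,y)+\frac{2}{N\theta}\int_0^1\mathbb E\Big|\sum_{k=1}^N\zeta_k\,\beta(t/L_k)\Big|\,dt\\
&\le A\,d(x,y)+\frac{2\sqrt{2|Z|N}}{N\theta}\\
&\le2A\,d(x,y).
\end{aligned}
$$
The second inequality uses orthogonality of the $\zeta_k$, and the third uses (5). The maps $12A\,\Phi$ and $J$ now give the constant $48A^2$. ∎

**Proof of Theorem 4.** By Proposition 11, (3) and Lemma 5, each $E_n^*$ is carried by a finite subset of $\mathbb G$ with constant $50A^2$. Dilate these sets and move them far apart by left translations. Then move their points into $M$, with distortion at most $3$, as in the proof of Theorem 1. Lemma 9 gives
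$$\Big(\bigoplus_{(n,m)\in\mathbb N^2}E_n^*\Big)_{\ell_1}\prec_{900A^2}\mathcal F(M).$$
This proves the first assertion. Duality, Lemma 10 and Pełczyński's method give $\mathrm{Lip}_0(M)\simeq U_{\aleph_0}$. By Theorem 1, this space is isomorphic to $\mathrm{Lip}_0(\ell_2)$. ∎
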